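# Eigenvalue minimizers under a perimeter constraint are analytic in every dimension, for almost every index

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minimizers of $\lambda_k+\mathrm{Per}$ in $\mathbb R^d$ are known to be analytic outside a singular set of dimension at most $d-8$. We prove that, in every dimension, the singular set is empty for all but $O(K^{1-1/d+\varepsilon})$ of the indices $k\le K$. For every large $k$ we confine it to $k^\varepsilon$ balls of radius $\lambda_k^{-1/2}$. We also prove that the rescaled minimizers converge to a ball in the Hausdorff distance as $k\to\infty$.

## 1. Introduction

Let $d\ge2$. Write $P$ for the De Giorgi perimeter and $\lambda_k(U)$ for the $k$-th Dirichlet eigenvalue of an open set $U\subset\mathbb R^d$ of finite measure. Up to dilation, minimizing $\lambda_k+P$, or minimizing $\lambda_k$ at fixed perimeter, is the same as solving
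$$p_k=\min\{P(U):\ \lambda_k(U)\le1\}.$$
We call a solution $\Omega$ a *$k$-minimizer* and identify it with its set of points of density one. It satisfies $\lambda_k(\Omega)=1$. Its singular set is $\Sigma=\partial\Omega\setminus\partial^*\Omega$, where $\partial^*\Omega$ is the reduced boundary.

### Previous results

De Philippis and Velichkov [DV] proved that minimizers exist, that they are bounded and connected, that $\partial^*\Omega$ is $C^{1,\alpha}$, and that $\dim\Sigma\le d-8$. See [DLPV] for related functionals. Bogosel [B, Theorem 4.1] proved that $\partial^*\Omega$ is analytic. To my knowledge this is the best known regularity theorem. For $d\ge8$ it leaves singularities possible for every $k\ge2$.

Convergence to a ball as $k\to\infty$ was proved for $d=2$ by Bucur and Freitas [BF]. Van den Berg [vdB] proved it in all dimensions for the problem restricted to convex sets; see also [F]. The unrestricted problem for $d\ge3$ is stated as open in [DV, Remark 1.4].

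### New results

Let $\omega_d=|B_1|$ and $w_d=(2\pi)^{-d}\omega_d$. Define $R_k$ by $w_d|B_{R_k}|=k$, so that $R_k=2\pi\omega_d^{-2/d}k^{1/d}$.

Call an index $k$ *$\eta$-round* if every $k$-minimizer has $\Sigma=\emptyset$ and, after a translation,
$$\partial\Omega=\{R_k(1+\varphi(\theta))\theta:\ \theta\in\mathbb S^{d-1}\},\qquad \varphi\text{ analytic},\quad\|\varphi\|_{C^1}\le\eta .$$

**Theorem 1.** *Let $d\ge2$ and $\eta,\varepsilon>0$. There is $C=C(d,\eta,\varepsilon)$ such that, for all integers $1\le M\le K$,*
$$\#\{k\in(K-M,K]:\ k\text{ is not }\eta\text{-round}\}\le CK^\varepsilon M^{1-1/d}.$$
*In particular, in every dimension, for a set of indices $k$ of density one, the entire boundary of every minimizer of $\lambda_k+P$ is analytic.*

The second theorem holds for all large indices.

**Theorem 2.** *Let $d\ge2$, $\varepsilon>0$ and $k\ge k_0(d,\varepsilon)$. Put $R=R_k$. Every $k$-minimizer $\Omega$ has the following properties.*

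*(a) The mean curvature of $\partial^*\Omega$ satisfies $0\le H\le k^\varepsilon$.*

*(b) The set $\Sigma$ is covered by at most $k^\varepsilon$ unit balls.*

*(c) After a translation, $B_{R-R^{1-1/(6d)}}\subset\Omega\subset B_{R+R^{1-1/(6d)}}$.*

For comparison with (b), covering $\partial\Omega$ requires at least $ck^{1-1/d}$ unit balls. Part (c) answers the question in [DV].

Both theorems concern global minimizers. I do not prove that $\Sigma$ is empty for every $k$, and the proof does not identify the exceptional indices.

### Method

We show that a singular point wastes at least $k^{-\varepsilon}$ of perimeter. Repairing it loses at most $k^\varepsilon$ eigenvalues, up to a negligible dilation. A singular point therefore forces $p_k-p_{k-m}\ge k^{-\varepsilon}$ for some $m\le k^\varepsilon$. This can happen only rarely, because $p_k$ grows like $k^{1-1/d}$.

## 2. Conventions and quoted results

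Constants $c,C>0$ depend only on $d$ unless indicated. Thresholds for "large $k$" may also depend on the fixed parameters $\varepsilon,\eta$, but never on the minimizer.

Throughout, $\Omega$ is a $k$-minimizer, $\mu=P(\Omega;\cdot)$, and
$$R=R_k,\qquad \tau=1+k^{-2},\qquad L=2\lceil\log_2k\rceil+3,\qquad\gamma=\tfrac{2d-3}{2d-1}<1-\tfrac1d .$$
Let $N(U,\lambda)=\#\{j:\lambda_j(U)\le\lambda\}$ and $U^{[t]}=\{x\in U:\operatorname{dist}(x,U^c)\le t\}$. The deviation of a set $E$ from minimality is
$$\Psi_E(x,r)=\sup\{P(E)-P(G):\ G\triangle E\Subset B_r(x)\},\qquad\Psi=\Psi_\Omega .$$

We use the following results.

**(K1) Minimizers** [DV, B]. The set $\Omega$ is open, bounded and connected. We have $\partial\Omega=\operatorname{spt}\mu$ and $\mu=\mathcal H^{d-1}|_{\partial\Omega}$. The set $\Sigma$ is closed, has dimension at most $d-8$, and is empty if $d\le7$. The hypersurface $\partial^*\Omega$ is analytic.

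Moreover, $\Omega$ solves the relaxed problem among measurable sets. Hence $P(G)\ge p_j$ whenever $G$ has finite measure and contains an open set $U$ with $\lambda_j(U)\le1$.

**(K2) Quantitative isoperimetry** [FMP]. If $|E|=|B_r|$, then some translate of $E$ satisfies
$$(|E\triangle B_r|/|B_r|)^2\le C\,(P(E)/P(B_r)-1).$$

**(K3) Monotonicity and Allard's theorem** [S, §17 and Theorem 24.2]. There are $\alpha,c_1>0$, depending only on $d$, with the following property. Let $E$ have locally finite perimeter, with $x\in\partial E=\operatorname{spt}P(E;\cdot)$. Suppose its boundary has generalized mean curvature bounded by $\alpha/r$ in $B_r(x)$. Then $P(E;B_r(x))\ge cr^{d-1}$. If also
$$P(E;B_r(x))\le(1+2\alpha)\omega_{d-1}r^{d-1},$$
then $\partial E$ coincides in $B_{c_1r}(x)$ with the graph of a function $f$ with $|\nabla f|\le1$ and $[\nabla f]_{C^{0,1/2}}\le r^{-1/2}$.

**(K4) Tamanini's theorem** [T, Theorem 1]. Let $0<\beta<1$. Suppose that $\partial E_j=\operatorname{spt}P(E_j;\cdot)$, that $E_j\to E$ in $L^1$, and that $\Psi_{E_j}(x,r)\le Cr^{d-1+\beta}$ for all $j$, all $x$ and all $r\le1$. If $x_j\in\partial E_j$ and $x_j\to x\in\partial^*E$, then $x_j\in\partial^*E_j$ for large $j$, and the normals satisfy $\nu_{E_j}(x_j)\to\nu_E(x)$.

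Set $p_j=0$ for $j\le0$. The sequence $p_j$ is nondecreasing. Taking disjoint unions of minimizers gives
$$p_j-p_{j-m}\le p_m\qquad(j\in\mathbb Z,\ m\ge1).\tag{1}$$

## 3. A Weyl law for minimizers

By (K1), $\Omega$ is *outward minimizing*: $P(G)\ge P(\Omega)$ for every $G\supset\Omega$ of finite measure. This observation and the density estimate (b) below come from [DV].

**Lemma 3.** *For all $x\in\mathbb R^d$ and $r,t>0$:*

*(a) $\mu(B_r(x))\le d\omega_dr^{d-1}$;*

*(b) $|B_r(x)\setminus\Omega|\ge2^{-d}|B_r|$ if $x\notin\Omega$;*

*(c) $|\Omega^{[t]}\cap B_r(x)|\le Ct\,\mu(B_{r+2t}(x))$. In particular, $|\Omega^{[t]}|\le Ctp_k$.*

*Proof.* Let $v(r)=|B_r(x)\setminus\Omega|$. Comparison with $\Omega\cup B_r(x)$ gives $\mu(B_r(x))\le v'(r)$ for a.e. $r$. This proves (a).

If $x\notin\Omega$, then $v(r)>0$ for all $r>0$. The isoperimetric inequality gives $d\omega_d^{1/d}v^{1-1/d}\le2v'$, and integration proves (b).

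By (b), $|B_{2t}(y)\setminus\Omega|\ge ct^d$ for every $y\in\Omega^{[t]}$. Hence
$$ct^d|\Omega^{[t]}\cap B_r(x)|\le\int_{|h|<2t}\int_{B_r(x)}|1_\Omega(y+h)-1_\Omega(y)|\,dy\,dh\le Ct^{d+1}\mu(B_{r+2t}(x)).\qquad\square$$

Let $q$ be a cube of side $a$. If $u\in H^1(q)$ has mean zero, or vanishes on at least half of $q$, the Poincaré inequality gives
$$\int_qu^2\le a^2\int_q|\nabla u|^2.\tag{2}$$
Call $q$ *heavy* for $U$ if $|U\cap q|>|q|/2$. For $u\in H_0^1(U)$, inequality (2) is automatic on cubes that are not heavy.

**Lemma 4.** *For bounded open $U$, $\lambda\in[1,2]$ and $\ell\ge1$,*
$$\big|N(U,\lambda)-w_d\lambda^{d/2}|U|\big|\le C\big(|U|/\ell+|U^{[\sqrt d\,\ell]}|\big).$$

*Proof.* Take a grid of cubes of side $\ell$. The Dirichlet and Neumann counting functions of each cube equal $w_d\lambda^{d/2}\ell^d+O(\ell^{d-1})$. The cubes contained in $U$ cover $U\setminus U^{[\sqrt d\ell]}$ up to a null set. Dirichlet bracketing gives the lower bound.

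Subdivide the other cubes into cubes of side $a\in[1/3,1/2]$. At most $C|U^{[\sqrt d\ell]}|$ of these are heavy. Impose two sets of linear conditions on $u\in H_0^1(U)$:

- $u$ has mean zero on each heavy small cube;
- on each large cube contained in $U$, $u$ is orthogonal to the Neumann eigenfunctions with eigenvalue at most $\lambda$.

By (2), every nonzero such $u$ satisfies $\int|\nabla u|^2>\lambda\int u^2$. So $N(U,\lambda)$ is at most the number of conditions. $\square$

**Lemma 5.** *We have $p_k=P(B_R)+O(R^{d-3/2})$. After a translation, $|\Omega\triangle B_R|\le CR^{d-1/4}$.*

*Proof.* Lemma 4 gives $N(B_r,1)\ge w_d|B_r|-Cr^{d-1/2}$ for $r\ge1$. So a ball of radius $R+C\sqrt R$ is admissible, and $p_k\le P(B_R)+CR^{d-3/2}$. By the isoperimetric inequality, $|\Omega|\le|B_R|+CR^{d-1/2}$.

Lemmas 3(c) and 4, with $\ell=\sqrt R$, now give
$$w_d|B_R|=k\le N(\Omega,1)\le w_d|\Omega|+CR^{d-1/2}.$$
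The isoperimetric inequality yields the lower bound for $p_k$, and (K2) yields the last assertion. $\square$

From now on $\Omega$ is translated as in Lemma 5.

## 4. Trading eigenvalues for perimeter

Let $k$ be large and $j\le2k$. Suppose that $G$ has finite measure and contains an open set $U$ with $N(U,\tau)\ge j$. Dilating by $\sqrt\tau$ and using (K1) and $p_{2k}=o(k)$, we get
$$P(G)\ge\tau^{-(d-1)/2}p_j\ge p_j-1/k.\tag{3}$$

The next lemma bounds the number of eigenvalues pushed above $\tau$ when a closed set is removed. It is related to the singular value estimates of [HKNSV]. The iteration of the Poincaré and Caccioppoli inequalities is in the spirit of Colding–Minicozzi and Kleiner [K].

**Lemma 6.** *Let $F$ be closed and put $F_t=\{\operatorname{dist}(\cdot,F)<t\}$. Then*
$$N(\Omega\setminus F,\tau)\ge k-C_0L\,|\Omega\cap F_L|,\qquad C_0=C_0(d).$$

*Proof.* Let $E$ be the span of the first $k$ eigenfunctions, extended by zero. Let $A:E\to E$ be the Dirichlet Laplacian of $\Omega$, so that $0\le A\le1$. For $u\in E$ and bounded Lipschitz $\chi$,
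$$\int|\nabla(\chi u)|^2=\int\chi^2uAu+\int|\nabla\chi|^2u^2.\tag{4}$$

Write $L=2n+1$ and take a grid of side $a=1/(2\sqrt d)$. Let $E'$ consist of those $u\in E$ for which $u,Au,\dots,A^nu$ have mean zero on every cube that is heavy for $\Omega$ and meets $F_{2n}$. The codimension of $E'$ is at most $C_0L|\Omega\cap F_L|$.

Fix $u\in E'$ with $\|u\|_2=1$, and put
$$b_j=\max_{0\le i\le j}\int_{F_{2j}}|A^iu|^2\le1 .$$
Let $1\le j\le n$ and $0\le i\le j$. Apply (2), and then (4) with a $1$-Lipschitz cutoff:
$$\int_{F_{2j}}|A^iu|^2\le a^2\int_{F_{2j+1}}|\nabla A^iu|^2\le a^2\int_{F_{2j+2}}\big(|A^iu||A^{i+1}u|+|A^iu|^2\big)\le2a^2b_{j+1}.$$
Thus $b_j\le b_{j+1}/4$, and $b_1\le4^{-n}$.

Now take $\chi=\min\{1,\operatorname{dist}(\cdot,F)\}$. Then $\chi u\in H_0^1(\Omega\setminus F)$ and $\int(\chi u)^2\ge1-b_1$. By (4), $\int|\nabla(\chi u)|^2\le1+2b_1$. So $\chi E'$ has the same dimension as $E'$, and the Rayleigh quotient on it is at most $1+4^{1-n}\le\tau$. $\square$

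We record two consequences for large $k$. First, let $G\supset\Omega\setminus F$ have finite measure. By (3),
$$P(\Omega)-P(G)\le p_k-p_{k-m}+1/k\qquad\text{for every integer }m\ge C_0L|\Omega\cap F_L|.\tag{5}$$
Second, let $B$ be a ball of radius $r\ge L^4$ and take $F=\partial B$. Since $L|F_L|\le CL^2r^{d-1}$,
$$N(\Omega\setminus\overline B,\tau)+N(\Omega\cap B,\tau)\ge k-Cr^{d-1/2}.\tag{6}$$

Inequality (1) bounds the cost of $m$ additional eigenvalues by $Cm^{1-1/d}$. We need a better bound when $m$ is much smaller than $k$. The deformation below is a volume-changing variation of the kind introduced by Almgren.

**Lemma 7.** *For large $k$ and all integers $m\ge L^{4d}$,*
$$p_k-p_{k-m}\le C(m^\gamma+m/R).$$

*Proof.* For $m\ge k/2$ this follows from $p_k\le Ck/R$. After replacing $k-m$ by $k$, it therefore suffices to prove
$$p_{k+m}-p_k\le C(m^\gamma+m/R)\qquad\text{for }L^{4d}\le m\le k.\tag{7}$$
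Define $\rho$ by $m=\rho^{d-1/2}$. Then $\rho\ge L^4$ and $m^\gamma=\rho^{d-3/2}$.

By Lemmas 3(c) and 5, the inradius of $\Omega$ is at least $c|\Omega|/p_k\ge c_0R$. If $\rho\ge c_0R$, then (7) follows directly from Lemma 5. So assume $\rho<c_0R$. Choose $y\in\Omega$ and $z\in\partial\Omega$ with $\operatorname{dist}(y,\Omega^c)=|y-z|=\rho$.

Fix $0\le\psi\in C_c^\infty(B_1)$ with $\int\psi=1$ and $\psi>0$ on $\overline B_{1/2}$. Put
$$g(w)=\rho^{-d}\int_\Omega\psi\Big(\frac{x-w}\rho\Big)dx .$$
Then $g(y)=1$, while $g(z)\le1-c$ by Lemma 3(b). Hence $\partial_eg(w)\le-c/\rho$ for some point $w$ and some unit vector $e$.

The field $X(x)=\rho\,\psi((x-w)/\rho)\,e$ is supported in $B=B_\rho(w)$. It satisfies $|DX|\le C$ and
$$\int_\Omega\operatorname{div}X=-\rho^{d+1}\partial_eg(w)\ge c\rho^d .$$
Let $\Phi=\mathrm{id}+\sigma X$ with $\sigma=C_1\rho^{-1/2}$, where $C_1=C_1(d)$ is chosen below. For large $k$, $\sigma$ is small, and $\Phi$ is a $2$-bi-Lipschitz diffeomorphism preserving $B$. Put $U=\Omega\cap B$. The area formula and Lemma 3(a) give
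$$|\Phi(U)|\ge|U|+c\sigma\rho^d,\qquad P(\Phi(\Omega))\le p_k+C\sigma\rho^{d-1}.$$

By Lemma 3, both $|U^{[t]}|$ and $|\Phi(U)^{[t]}|$ are at most $Ct\rho^{d-1}$ for $t\le\rho$. Lemma 4 with $\ell=\sqrt\rho$ yields
$$N(\Phi(U),\tau)\ge N(U,\tau)+c\sigma\rho^d-C\rho^{d-1/2}.$$
The set $\Phi(\Omega)$ contains the disjoint open sets $\Omega\setminus\overline B$ and $\Phi(U)$. By (6),
$$N(\Phi(\Omega),\tau)\ge k+(cC_1-C)m,$$
with $c,C$ independent of $C_1$. Choose $C_1$ so that $cC_1-C\ge1$. Then (3) gives $p_{k+m}\le p_k+C\rho^{d-3/2}$, which proves (7). $\square$

**Corollary 8.** *For large $k$, all $x$ and all $r\ge L^4$,*
$$\Psi(x,r)\le Cr^{d-1}\big(r^{-1/(2d-1)}+r/R\big).$$

*Proof.* Let $B=B_r(x)$. We have $N(\Omega\cap B,\tau)\le N(B,2)\le Cr^d$. So (6) gives $N(\Omega\setminus\overline B,\tau)\ge k-m$ with $m=\lceil Cr^d\rceil\ge L^{4d}$. Apply (3) and Lemma 7, noting that $d\gamma=d-1-\frac1{2d-1}$. $\square$

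## 5. The curvature bound

We first put the optimality condition of [BO, B] in a form that holds across $\Sigma$. As in those papers, the proof uses convex separation. For $X\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ set
$$P'(X)=\int\operatorname{div}_{\partial\Omega}X\,d\mu,\qquad Q_X(u)=\int\Big(2DX\nabla u\cdot\nabla u-(|\nabla u|^2-u^2)\operatorname{div}X\Big).$$

**Lemma 9.** *There is a finite family $V=(v_1,\dots,v_n)$ of eigenfunctions with eigenvalue $1$ such that $|V|^2\le Ck$ and*
$$P'(X)=\sum_iQ_X(v_i)\qquad\text{for all }X.\tag{8}$$
*In particular, $H=|\nabla V|^2$ on $\partial^*\Omega$.*

*Proof.* Let $E_1$ be the eigenspace of the eigenvalue $1$, and let $E_0$ be the sum of the lower eigenspaces. Let $q_X$ be the minimum of $Q_X$ on the unit sphere of $E_1$.

Take $u=u_0+u_1\in E_0\oplus E_1$ of norm one. For small $t>0$, put $\Phi_t=\mathrm{id}+tX$ and $u^t=u\circ\Phi_t^{-1}$. With constants that may depend on $\Omega$ and $X$,
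$$\begin{aligned}\int\big(|\nabla u^t|^2-|u^t|^2\big)&=\int(|\nabla u|^2-u^2)-tQ_X(u)+O(t^2)\\&\le-c\|u_0\|_2^2-tq_X+Ct\|u_0\|_2+O(t^2)\le-tq_X+O(t^2).\end{aligned}$$
Also $\int|u^t|^2=1+O(t)$. Hence $\lambda_k(\Phi_t(\Omega))\le1-tq_X+O(t^2)$. Since $\Omega$ minimizes $\lambda_k^{(d-1)/2}P$, we obtain
$$P'(X)\ge\kappa q_X,\qquad\kappa=\tfrac{d-1}2p_k .\tag{9}$$

Let $\mathcal K$ be the compact convex set of nonnegative symmetric operators on $E_1$ with trace $\kappa$. Regard $Q_X$ as a symmetric operator on $E_1$. For any fields $X_1,\dots,X_l$, the compact convex set
$$\big\{\big(\operatorname{tr}(ZQ_{X_j})-P'(X_j)\big)_{j\le l}:\ Z\in\mathcal K\big\}$$
contains $0$. Otherwise separation would give a linear combination $X$ violating (9). By the finite intersection property, a single $Z$ works for all $X$. Diagonalizing $Z$ gives (8) with $\sum\|v_i\|_2^2=\kappa$.

Domination by the free heat kernel gives $\|v_i\|_\infty\le C\|v_i\|_2$. Hence $|V|^2\le C\kappa\le Ck$. Finally, if $X$ is supported away from $\Sigma$, integration by parts gives $Q_X(v_i)=\int|\nabla v_i|^2X\cdot\nu\,d\mu$. $\square$

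For $x_0\in\partial\Omega$ write $S(r)=\sup_{B_r(x_0)}|V|^2$. The next lemma localizes the distance-function barrier of [DV]. Its constant does not depend on the number of components of $V$.

**Lemma 10.** *For $r\le1$, we have $|\nabla V|^2\le CS(r)/r^2$ a.e. in $B_{r/2}(x_0)$.*

*Proof.* Let $\delta=\operatorname{dist}(\cdot,\Omega^c)$.

*Step 1: if a smooth $\varphi$ touches $\delta$ from below at $x\in\Omega$, then $|\nabla\varphi(x)|=1$ and $\Delta\varphi(x)\le0$.*

Let $z\in\partial\Omega$ be nearest to $x$, and put $e=(x-z)/|x-z|$. Since $\varphi$ also touches $|\cdot-z|$ from below, $\nabla\varphi(x)=e$ and $\partial_{ee}\varphi(x)\le0$.

Suppose $\Delta\varphi(x)>0$, and set $f(y)=\varphi(y+x-z)-\delta(x)-|y-z|^4$. Then $f(z)=0$. On a small ball $B$ around $z$, the field $\xi=\nabla f/|\nabla f|$ has positive divergence, and $f(y)\le-|y-z|^4$ for $y\in B\setminus\Omega$.

For small $t>0$, the set $W=(B\cap\{f>-t\})\setminus\Omega$ therefore has positive measure and is compactly contained in $B$. For a.e. such $t$,
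$$0<\int_W\operatorname{div}\xi\le\mu(B\cap\{f>-t\})-\mathcal H^{d-1}\big((B\cap\{f=-t\})\setminus\Omega\big)=P(\Omega)-P(\Omega\cup W).$$
This contradicts outward minimality.

*Step 2: a barrier.* Let $v\in E_1$ satisfy $|v|\le1$ on $B_\rho(z)$, where $z\in\partial\Omega$ and $\rho\le1$. By Lemma 3(b) and Wiener's criterion, $v$ is continuous and vanishes on $\partial\Omega$. Put
$$b=|\cdot-z|^2/\rho^2+(2d+2)\,g(\delta/\rho),\qquad g(t)=2t-t^2/2 .$$
Then $v\le b$ on $\partial(\Omega\cap B_\rho(z))$. On $[0,1]$ we have $g'\ge1$ and $g''=-1$. At an interior maximum of $v-b$, Step 1 would thus give
$$\Delta v\le\big(2d-(2d+2)\big)/\rho^2\le-2 .$$
This is impossible because $\Delta v=-v\ge-1$. Hence $|v(x)|\le b(x)\le C|x-z|/\rho$ in $B_\rho(z)$.

*Step 3: the gradient.* Let $v=a\cdot V$ with $|a|=1$, and let $x\in\Omega\cap B_{r/2}(x_0)$. If $\delta(x)\ge r/8$, use the interior gradient estimate on $B_{r/8}(x)$. Otherwise apply Step 2 with $\rho=r/4$ at a boundary point nearest to $x$, and then the interior estimate on $B_{\delta(x)}(x)$. In both cases $|\nabla v(x)|\le CS(r)^{1/2}/r$. Choosing $a$ parallel to $\partial_jV(x)$, for each $j$ in turn, proves the lemma. $\square$

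The next lemma says that when $V$ is large near the boundary, it decays quickly on smaller balls. The reason is that the perimeter term in (8) is then negligible, so that $V$ obeys unique continuation across $\partial\Omega$.

**Lemma 11.** *For every $\theta\in(0,1)$ there is $\Lambda=\Lambda(d,\theta)\ge1$ such that, for every $k$, every $k$-minimizer, every $x_0\in\partial\Omega$ and every $r\le1/\Lambda$,*
$$S(r/16)\le\max\{\theta S(r),\Lambda r\}.$$

*Proof.* Suppose not. Then there are $\Omega_j,V_j,x_j$ and $r_j\le1/j$ with $S_j(r_j/16)>\theta S_j(r_j)$ and $S_j(r_j)>jr_j$. Put
$$W_j(y)=\frac{V_j(x_j+r_jy)}{S_j(r_j)^{1/2}},\qquad u_j=|W_j|^2,\qquad\Gamma_j=(\partial_aW_j\cdot\partial_bW_j)_{a,b\le d}.$$
By Lemma 10, along a subsequence, $u_j\to u$ uniformly on $B_{1/2}$. We may also assume that $\nabla u_j\to\nabla u$ and $\Gamma_j\to\Gamma\ge0$ weakly-$*$ in $L^\infty(B_{1/2})$.

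*Step 1: the limit equations.* In $B_{1/2}$ we have
$$\Delta u=2\operatorname{tr}\Gamma,\qquad\operatorname{div}\big(2\Gamma-(\operatorname{tr}\Gamma)I\big)=0,\qquad(\xi\cdot\nabla u)^2\le4u\,\Gamma\xi\cdot\xi\quad(\xi\in\mathbb R^d).\tag{10}$$

For the first relation, test the equation of each eigenfunction $v$ with $\zeta v$, where $\zeta\in C_c^\infty(\mathbb R^d)$. This gives $\Delta u_j=2\operatorname{tr}\Gamma_j-2r_j^2u_j$ in $\mathbb R^d$.

For the second, rescale (8) and use Lemma 3(a). For $Y\in C_c^\infty(B_{1/2};\mathbb R^d)$,
$$\Big|\int2\Gamma_j:DY-(\operatorname{tr}\Gamma_j-r_j^2u_j)\operatorname{div}Y\Big|\le C\|DY\|_\infty\frac{r_j}{S_j(r_j)}\to0 .$$

For the third, pass to the limit in
$$t^2u_j+t\,\xi\cdot\nabla u_j+\Gamma_j\xi\cdot\xi=|tW_j+\partial_\xi W_j|^2\ge0\qquad(t\in\mathbb R).$$

*Step 2: vanishing to infinite order.* We have $\sup_{B_{1/16}}u\ge\theta$. By Lemma 3(b) and uniform convergence, $\{u=0\}\cap B_{1/16}$ has positive measure. Move the origin to a density point of this set. Then (10) holds near $\overline B_{1/4}$, and $u\not\equiv0$ in $B_{1/4}$. Since $u\ge0$ is subharmonic,
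$$\sup_{B_{t/2}}u\le2^d\frac{|\{u>0\}\cap B_t|}{|B_t|}\sup_{B_t}u=o(1)\sup_{B_t}u\qquad(t\to0).$$
So $u$ vanishes to infinite order at $0$.

*Step 3: Almgren's frequency function.* For $t\le1/4$ put $\phi=(t^2-|y|^2)_+$ and
$$h(t)=\int u\phi,\qquad D(t)=\int\phi^2\operatorname{tr}\Gamma,\qquad J(t)=\int\phi\,\Gamma y\cdot y .$$
The first relation in (10) gives $D=2\int\phi\,y\cdot\nabla u$. Consequently
$$th'=(d+2)h+D/2 .$$
The third relation and the Cauchy–Schwarz inequality give $D^2\le16hJ$. Testing the second relation with $\phi^2y$ gives $4\int\phi|y|^2\operatorname{tr}\Gamma=(d-2)D+8J$. Therefore
$$tD'=4D+4\int\phi|y|^2\operatorname{tr}\Gamma=(d+2)D+8J .$$
Wherever $h>0$, it follows that
$$t(D/h)'=(8hJ-D^2/2)/h^2\ge0 .$$
Since $h(1/4)>0$, the quotient $th'/h$ is bounded by some $n_0<\infty$ on the interval where $h>0$. Integrating gives $h(t)\ge h(1/4)(4t)^{n_0}$ there, and hence on all of $(0,1/4]$. This contradicts Step 2. $\square$

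**Proof of Theorem 2(a).** Apply Lemma 11 with $16\theta=16^{-1/\varepsilon}$. Put $r_i=16^{-i}/\Lambda$ and $e_i=S(r_i)/r_i$. Then $e_0\le C\Lambda k$ and $e_{i+1}\le\max\{16^{-1/\varepsilon}e_i,16\Lambda\}$.

Let $i$ be the least integer with $16^i\ge k^\varepsilon$. Then $e_i\le C\Lambda$. For $x_0\in\partial^*\Omega$, Lemmas 9 and 10 give
$$0\le H(x_0)\le Ce_i/r_i\le C\Lambda^2k^\varepsilon .$$
Using $\varepsilon/2$ in place of $\varepsilon$ removes the constant for large $k$. $\square$

The bounded function $H$ is also the generalized mean curvature of the whole boundary. Indeed, $\mathcal H^{d-2}(\Sigma)=0$. Covering $\Sigma$ by small balls and using Lemma 3(a), we find cutoffs $\zeta_j$ that vanish near $\Sigma$ and satisfy $\int(|1-\zeta_j|+|\nabla\zeta_j|)\,d\mu\to0$. Testing with $\zeta_jX$ gives $P'(X)=\int HX\cdot\nu\,d\mu$ for all $X$. So (K3) applies at every point of $\partial\Omega$.

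## 6. Convergence to the ball

**Proof of Theorem 2(c).** Suppose $x\notin\Omega$ and $|x|=R-t$ with $t>0$. Lemmas 3(b) and 5 give $t^d\le CR^{d-1/4}$. This proves the inner inclusion.

For the outer inclusion, put $T=R^{1-1/(5d)}$ and, for $t\ge R$,
$$v(t)=\max\{|\Omega\setminus B_t|,R^{1/2}\}\le CR^{d-1/4}.$$
Given $t\ge R$, choose $t'\in(t+T/2,t+T)$ with $\mu(\partial B_{t'})=0$ and $\mathcal H^{d-1}(\Omega\cap\partial B_{t'})\le2v(t)/T$.

Apply (5) with $F=\mathbb R^d\setminus B_{t'}$, $G=\Omega\cap B_{t'}$ and $m=\lceil C_0Lv(t)\rceil$. This is allowed because $L\le T/2$. Since $m\ge L^{4d}$, Lemma 7 gives
$$\begin{aligned}P(\Omega\setminus B_{t'})&=P(\Omega)-P(G)+2\mathcal H^{d-1}(\Omega\cap\partial B_{t'})\\&\le C\Big((Lv(t))^\gamma+\frac{Lv(t)}R+\frac{v(t)}T\Big)=o(1)\,v(t)^{1-1/d}.\end{aligned}\tag{11}$$
Here $o(1)\to0$ as $k\to\infty$, uniformly in $t$, because $\gamma<1-1/d$ and $R^{1/2}\le v(t)\le CR^{d-1/4}$.

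The isoperimetric inequality now gives $v(t+T)\le\max\{v(t)/2,R^{1/2}\}$. After $O(\log R)$ steps we reach $v(t)=R^{1/2}$. One more use of (11) gives a radius $t_1\in[R,R+CT\log R]$ with
$$\mu(\mathbb R^d\setminus B_{t_1})\le R^{1/2}.\tag{12}$$

Let $t_2=\sup_\Omega|x|$, and suppose $t_1<t<t_2$. The sphere $\partial B_t$ meets $\Omega$ because $\Omega$ is connected. It is not contained in $\Omega$: otherwise radial projection would map $\partial\Omega\setminus B_t$ onto $\partial B_t$, contradicting (12). So $\partial B_t$ meets $\partial\Omega$.

We can therefore find at least $(t_2-t_1)/2-1$ disjoint unit balls centred on $\partial\Omega$ and lying outside $B_{t_1}$. By (K3) and Theorem 2(a), used with a small exponent, each has $\mu$-measure at least $R^{-1/4}$. Then (12) gives $t_2\le t_1+CR^{3/4}$. Hence $t_2<R+R^{1-1/(6d)}$ for large $k$. $\square$

## 7. The singular set

Fix $0<\varepsilon\le1/(4d)$, and put
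$$s=k^\varepsilon,\qquad m_k=\lceil s^{d+1}\rceil .$$
For large $k$ we have $s\ge L^4$ and
$$C_0L|B_{s+L}|\le m_k,\qquad 1/k\le\tfrac12s^{-2d},\qquad\|H\|_\infty\le\alpha s.\tag{13}$$
The last inequality is Theorem 2(a) with exponent $\varepsilon/2$.

**Proposition 12.** *Let $k$ be large and $x\in\partial\Omega$. If $\Psi(x,s)\le s^{-2d}$, then $x\notin\Sigma$, and $\Psi(x,r)\le Csr^d$ for all $r\le c_1/(2s)$.*

*Proof.* Put $\Theta(r)=\mu(\overline B_r(x))/(\omega_{d-1}r^{d-1})$. We claim that $\Theta(1/s)\le1+\alpha$ for large $k$.

Suppose this fails along a sequence $k\to\infty$ of minimizers and points. Fix $t_0>0$ such that
$$\mathcal H^{d-1}(\mathbb S^{d-1}\cap\overline B_t(y))<(1+\alpha)\omega_{d-1}t^{d-1}\qquad(y\in\mathbb S^{d-1},\ 0<t\le t_0).$$
Let $r_k$ be the largest $r\in[1/s,t_0R]$ with $\Theta(r)\ge1+\alpha$. It exists by upper semicontinuity.

By Lemma 5, $\Omega/R\to B_1$ in $L^1$ and the perimeters converge. So the perimeter measures converge weakly. Also $|x|/R\to1$ by Theorem 2(c). The choice of $t_0$ therefore forces $r_k/R\to0$.

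Set $G_k=(\Omega-x)/r_k$. For each fixed $T>0$,
$$\Psi_{G_k}(0,T)=r_k^{1-d}\Psi(x,Tr_k)\to0 .$$
Indeed, if $Tr_k\le s$, this quantity is at most $s^{d-1}s^{-2d}$. If $Tr_k>s$, Corollary 8 bounds it by $CT^{d-1}(s^{-1/(2d-1)}+Tr_k/R)$.

By Lemma 3(a), a subsequence of $G_k$ converges in $L^1_{\rm loc}$ to a set $G$. We may assume that $\mathcal H^{d-1}((G_k\triangle G)\cap\partial B_T)\to0$ for a.e. $T$. If $G'\triangle G\Subset B_T$, comparing $G_k$ with $(G'\cap B_T)\cup(G_k\setminus B_T)$ gives, for a.e. $T$,
$$\limsup_kP(G_k;B_T)\le P(G';B_T).$$
Together with lower semicontinuity, this shows that $G$ is locally perimeter minimizing and that $P(G_k;B_T)\to P(G;B_T)$ for a.e. $T$. By the definition of $r_k$,
$$(1+\alpha)\omega_{d-1}\le P(G;B_T)\le(1+\alpha)\omega_{d-1}T^{d-1}\qquad\text{for a.e. }T>1 .$$
The upper bound lets us apply (K3) at a point of $\partial G$ with arbitrarily large radii. Hence $\partial G$ is a hyperplane. This contradicts the lower bound as $T\downarrow1$, and proves the claim.

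By the claim and (13), we can apply (K3) to $\Omega$ with radius $1/s$. Thus $\partial\Omega\cap B_{c_1/s}(x)$ is a $C^1$ graph, and it contains no point of $\Sigma$.

Extend the outer normal to $B_{c_1/(2s)}(x)$ so that it is constant in the graph direction. This gives a unit field $\xi$ with $|\operatorname{div}\xi|\le\|H\|_\infty$. If $G\triangle\Omega\Subset B_r(x)$ and $r\le c_1/(2s)$, the divergence theorem gives
$$P(\Omega)-P(G)\le\int(1_\Omega-1_G)\operatorname{div}\xi\le Csr^d.\qquad\square$$

**Proof of Theorem 2(b).** Assume $\Sigma\neq\emptyset$. Choose a maximal family $x_1,\dots,x_J\in\Sigma$ with mutual distances at least $3s$. By Proposition 12, a modification inside $B_s(x_i)$ lowers the perimeter by more than $s^{-2d}$.

Make all these modifications at once, and apply (5) with $F=\bigcup_i\overline B_s(x_i)$ and $m=Jm_k$. By (13), (1) and Lemma 5,
$$Js^{-2d}\le p_{Jm_k}+1/k\le C(Js^{d+1})^{1-1/d}.$$
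Hence $J\le Cs^{3d^2}$. The balls $B_{3s}(x_i)$ cover $\Sigma$, so $Cs^{3d^2+d}$ unit balls suffice. Since $\varepsilon$ can be taken arbitrarily small, (b) follows. $\square$

**Proof of Theorem 1.** Call $k$ *good* if
$$p_k-p_{k-m_k}\le\tfrac12k^{-2d\varepsilon}.$$

*Step 1: few indices fail to be good.* Put $m=m_K$. By monotonicity, telescoping and (1),
$$\sum_{K-M<k\le K}(p_k-p_{k-m_k})\le\sum_{i=0}^{m-1}(p_{K-i}-p_{K-M-i})\le mp_M\le CK^{(d+1)\varepsilon}M^{1-1/d}.$$
So at most $CK^{(3d+1)\varepsilon}M^{1-1/d}$ indices in $(K-M,K]$ are not good. Since $\varepsilon$ can be taken arbitrarily small, it remains to show that every large good $k$ is $\eta$-round.

*Step 2: the singular set is empty.* Let $k$ be large and good, and let $\Omega$ be any $k$-minimizer. Apply (5) with $F=\overline B_s(x)$ and use (13). This gives $\Psi(x,s)\le s^{-2d}$ for every $x$. By Proposition 12, $\Sigma=\emptyset$. By (K1), all of $\partial\Omega$ is analytic.

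*Step 3: uniform almost minimality.* Put $\beta=\varepsilon/(2d)$. We claim that
$$r^{1-d}\Psi(x,r)\le C(r/R)^\beta\qquad(x\in\mathbb R^d,\ 0<r\le R).\tag{14}$$

First let $r\le s^{-2}$. If $B_r(x)$ misses $\partial\Omega$, then $\Psi(x,r)=0$. Otherwise $B_r(x)$ lies in a ball of radius $2r$ centred on $\partial\Omega$. Proposition 12 then bounds the left side of (14) by
$$Csr\le Cr^{1/2}\le Cr^\beta s^{-1/2}\le C(r/R)^\beta .$$

Now let $r\ge s^{-2}$. Then $r/R\ge1/k$, so $(r/R)^\beta\ge s^{-1/(2d)}$. If $r\le s$, Step 2 bounds the left side of (14) by $s^{2(d-1)}s^{-2d}=s^{-2}$. If $s\le r\le R$, Corollary 8 bounds it by $C(s^{-1/(2d-1)}+r/R)$. This proves (14).

*Step 4: roundness.* As $k\to\infty$ through good indices, the sets $\Omega/R$ converge to $B_1$ in $L^1$. By (14) they satisfy the hypothesis of (K4). By Theorem 2(c), their boundaries converge uniformly to $\mathbb S^{d-1}$. Hence (K4) and compactness give
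$$\sup_{x\in\partial\Omega}\big|\nu_\Omega(x)-x/|x|\big|\to0,$$
uniformly over the choice of minimizer.

In particular, $\nu_\Omega(x)\cdot x>0$ on $\partial\Omega$ for large good $k$. A ray from the origin can then cross $\partial\Omega$ only outwards, so it meets $\partial\Omega$ exactly once, and transversally. By the implicit function theorem, $\partial\Omega$ is the radial graph of an analytic function $R(1+\varphi)$. Theorem 2(c) gives $\|\varphi\|_\infty\to0$, and the convergence of the normals gives $\|\nabla\varphi\|_\infty\to0$. Thus every large good $k$ is $\eta$-round. $\square$
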